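\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cK{\mathcal{K}}
\def\cU{\mathcal{U}}
\def\bC{\mathbb{C}}
\def\bF{\mathbb{F}}
\def\bE{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\bfC{\mathbf{C}}
\def\ffi{\varphi}
\def\eps{\varepsilon}
\def\Tr{\mathrm{Tr}}
\def\tr{\mathrm{tr}}
\def\U{\mathrm{U}}

\begin{document}

\title[Matricial embeddings of free group factors]
{Matricial embeddings of free group factors are never existential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Applying the transportation cost inequality to random matrix approximations,
we prove that no embedding of a free group factor into a matrix ultraproduct
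is existential. We also prove the conjecture of Hayes, Jekel and Kunnawalkam
Elayavalli that the Haar random embedding is weakly coarse.
\end{abstract}

\maketitle

\section*{Introduction}

An inclusion $\cN\subset\cM$ of tracial von Neumann algebras is
\emph{existential} if every finite system of moment conditions with
coefficients in $\cN$ that has a solution in $\cM$ has approximate solutions
in $\cN$. Each sequence of microstates $U^{(N)}$ for the generators of the free
group factor $L(\bF_n)$ embeds it into an ultraproduct of matrix algebras. By
D.~Voiculescu's theorem \cite{V}, independent Haar unitaries form such a
sequence, and they define the \emph{random embedding}. For an existential
embedding, the limit of every optimization problem
$$
\sup\bigl\{\tr\,p(U^{(N)},V_1,\dots,V_s):V_1,\dots,V_s\in\U(N)\bigr\},
$$
with $p$ a self-adjoint polynomial, could be computed inside $L(\bF_n)$.

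B.~Hayes, D.~Jekel and S.~Kunnawalkam Elayavalli \cite[Conjecture 1.2]{HJK}
conjectured that the random embedding is existential, with \cite{JK} as
evidence. They pointed out that it is open whether $L(\bF_2)$ has \emph{any}
existential embedding into a matrix ultraproduct (see also \cite{KE}).
J.~Peterson \cite[Theorem 7.10]{Pe} had ruled out existential embeddings in the
opposite direction, into an ultrapower of $L(\bF_n)$. A related discrepancy
between matrices and free probability, that of the two free entropies, was
recently found in \cite{O} (see also \cite{J}). The paper \cite{HJK} also
contains a weaker conjecture, the \emph{random Akemann-Ostrand property}
\cite[Conjecture 1.1]{HJK}. It says that the orthogonal complement of
$L(\bF_n)$ in the random embedding is weakly contained in the coarse bimodule.

On the other hand, F.~Hiai and Y.~Ueda \cite{HU} obtained their free
transportation cost inequality (TCI) by approximating a tracial distribution
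with measures on matrices and applying M.~Talagrand's TCI \cite{T} to these
measures. The method works because the constant in the TCI matches the scale
$N^2$ of the entropy of microstates. We will show that no
existential embedding exists, and one estimate in the proof (Lemma
\ref{L-1.1}) applies Talagrand's TCI at the same scale.

Since the microstates are arbitrary, we need a system of inequalities that is
solvable over all of them. The pigeonhole principle supplies one: a map from
$\U(N)$ to a bounded set must almost identify two points that are not too
close. We choose the map so that this cannot happen in the free group factor.
A solution there would be a function of the generators and would move
continuously with them. A small deformation then produces many solutions whose
joint description has small entropy. By the TCI, conditioning on this
description moves the random matrices too little for all the inequalities to
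hold.

The use of many correlated solutions is borrowed from the overlap gap method
for random optimization problems \cite{GS,RV,HS}, and the closest classical
example is number partitioning \cite{GK}. The deformation is S.~Popa's free
malleable deformation \cite{Po}. Bounds on expectations by the entropy of a
choice, and their use in chaining, appear in \cite{XR,AAV}.

After preliminaries in \S1, we prove in \S2 that neither a free group factor
nor a free product of II$_1$ factors embeds existentially into a matrix
ultraproduct (see Theorem \ref{T-2.1}). The remaining sections show, by a
separate argument, that the weaker conjecture is nevertheless true. In \S3 we
bound the norms of polynomials in left and right multiplications by the same
GUE matrices (see Theorem \ref{T-3.1}), and in \S4 we pass to Haar unitaries
(see Theorem \ref{T-4.1}). Such bounds were known for multiplication on one
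side \cite{HT}, for independent matrices on the two sides \cite{BeC,BC2,CGH},
and for the action by conjugation \cite{Ha,BC1}.

\section{Preliminaries}

\subsection{Notations}
Tracial von Neumann algebras $(\cM,\tau)$ carry faithful normal tracial states,
and embeddings preserve them. On $M_N(\bC)$ we use $\tr=N^{-1}\Tr$. For a
rectangular matrix $x$ over $\cM$ we put
$\|x\|_p:=((\Tr\otimes\tau)|x|^p)^{1/p}$. Thus $\|xy\|_1\le\|x\|_2\|y\|_2$, and
$\|x\|_1\le\|x\|_2$ when $x$ is a single column. The orthogonal projection of
$L^2(\cM)$ onto $\bC1$ is denoted by $Q$. For unitaries $y,y'$ we use the
pseudo-metric
$$
d(y,y'):=\min_{|\zeta|=1}\|y-\zeta y'\|_2=\bigl(2-2|\tau(y^*y')|\bigr)^{1/2}.
$$
Circular elements are normalized by $\tau(c^*c)=1$. A \emph{Ginibre array} is a
rectangular array of independent $N\times N$ matrices whose entries are
independent centered complex Gaussians of variance $1/N$.

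We use two standard facts freely. First, an $\eps$-separated subset of a ball
of radius $R$ in $\mathbb{R}^D$ has at most $(1+2R/\eps)^D$ points. Second,
independent Haar unitary, GUE and Ginibre matrices are almost surely bounded in
norm as $N\to\infty$, and they are asymptotically free from each other and from
norm-bounded deterministic matrices having a limit distribution (see \cite{V}
and \cite[Chap.~5]{AGZ}).

\subsection{Existential embeddings}
A \emph{matrix ultraproduct} is a tracial ultraproduct
$\prod_{i\to\omega}M_{N_i}(\bC)$ with $N_i\to\infty$ along $\omega$. An
inclusion $\cN\subset\cM$ is \emph{existential} if the following holds for all
finite tuples $x$ in $\cN$ and $y$ in the unit ball of $\cM$: any finitely many
$*$-moments of $(x,y)$ can be approximated arbitrarily well by those of
$(x,y^0)$, with $y^0$ in the unit ball of $\cN$. We need the following facts.
\begin{itemize}
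\item[$1^\circ$] If $y$ consists of unitaries, then $y^0$ may be chosen to
consist of unitaries, by polar decomposition.
\item[$2^\circ$] If $e\in\cN$ is a non-zero projection, then
$e\cN e\subset e\cM e$ is existential (replace $y^0$ by $ey^0e$). When $\cM$ is
a matrix ultraproduct, so is $e\cM e$.
\item[$3^\circ$] For an integer $q\ge2$, the corner of trace $1/q$ of
$L(\bF_t)$ is $L(\bF_{1+(t-1)q^2})$, and $L(\bF_t)*L(\bF_{t'})=L(\bF_{t+t'})$
\cite{Dy}. For II$_1$ factors $\cN_1,\cN_2$, the corner of trace $1/q$ of
$\cN_1*\cN_2$ is $\cN_1^{1/q}*\cN_2^{1/q}*L(\bF_{q^2-1})$ \cite{DR}.
\end{itemize}

\subsection{TCI for conditioned random matrices}
Let $\gamma_N$ be the distribution of a Ginibre array of any shape. Its density
is proportional to $\exp(-N^2\|C\|_2^2)$. Hence Talagrand's TCI \cite{T} reads
\begin{equation}\label{F-1.1}
W_2(\lambda,\gamma_N)^2\le\frac1{N^2}S(\lambda,\gamma_N),
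\end{equation}
where $W_2$ is the quadratic Wasserstein distance for $\|\cdot\|_2$ and $S$ is
the relative entropy (compare \cite[Lemmas 1.3 and 2.4]{HU}). We apply it to
conditional distributions.

\begin{lemma}\label{L-1.1}
Let $C$ be a Ginibre array, and let $\xi$ be a random variable on the same
probability space taking at most $e^{HN^2}$ values. Let $\widetilde C$ be a copy
of $C$ independent of $(C,\xi)$. If, for each value $x$ of $\xi$, the function
$\ffi_x$ is $\Lambda$-Lipschitz for $\|\cdot\|_2$, then
$$
\bigl|\bE\,\ffi_\xi(C)-\bE\,\ffi_\xi(\widetilde C)\bigr|\le\Lambda\sqrt H.
$$
\end{lemma}

\begin{proof}
Put $p_x:=\bP(\xi=x)$. The distribution $\lambda_x$ of $C$ given $\xi=x$ has
density at most $1/p_x$ with respect to $\gamma_N$, so
$S(\lambda_x,\gamma_N)\le-\log p_x$. By \eqref{F-1.1} and the Schwarz
inequality, the left-hand side is at most
$$
\Lambda\sum_xp_xW_2(\lambda_x,\gamma_N)
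\le\frac\Lambda N\Bigl(-\sum_xp_x\log p_x\Bigr)^{1/2}\le\Lambda\sqrt H.
\qedhere
$$
\end{proof}

\subsection{A column of words}
Let $g=(g_1,\dots,g_8)$ be unitaries in $\cM$, and let $\ell\ge1$. Let $W$ be
the set of the $16^{4\ell}$ sequences $w=(a_1,\dots,a_{4\ell})$ of symbols
$g_1^{\pm1},\dots,g_8^{\pm1}$. For a unitary $y\in\cM$ put
$$
w(y):=(a_1ya_2)(a_3y^*a_4)\cdots
(a_{4\ell-3}ya_{4\ell-2})(a_{4\ell-1}y^*a_{4\ell}).
$$
Define the column $f(y):=|W|^{-1/2}(w(y))_{w\in W}$ and the kernel
$K(y,y'):=f(y)^*f(y')\in\cM$. Then $K(y,y)=1$, and $f(\zeta y)=f(y)$ whenever
$|\zeta|=1$.

The next lemma says that $f$ varies on the scale $\ell^{-1/2}$. Its first part
is the Markov type inequality for Hilbert spaces \cite{Ba}.

\begin{lemma}\label{L-1.2}
Let $y,y'\in\cM$ be unitaries.
\begin{itemize}
\item[(1)] We have $\|f(y)-f(y')\|_2\le\sqrt{2\ell}\,d(y,y')$.
\item[(2)] If $g_1,\dots,g_8$ are free Haar unitaries and $W^*(g)$ is a free
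product component of $\cM$, then
$\|K(y,y')\|_2\le\exp(-\ell\,d(y,y')^2/4)$.
\end{itemize}
\end{lemma}

\begin{proof}
On $L^2(\cM)$ consider the self-adjoint contraction
$\Phi x:=\frac1{16}\sum_i(g_i^*xg_i+g_ixg_i^*)$, the unitary $\Theta x:=y^*xy'$,
and $B:=\Phi\Theta\Phi$. Averaging over the letters one at a time gives
$K(y,y')=(B^*B)^\ell1$.

(1) Since $1-t^\ell\le\ell(1-t)$ on $[0,1]$ and
$\|B1\|_2\ge|\tau(y^*y')|$, we get
$$
\tfrac12\|f(y)-f(y')\|_2^2=1-\bigl\langle(B^*B)^\ell1,1\bigr\rangle
\le\ell\bigl(1-|\tau(y^*y')|^2\bigr)\le\ell\,d(y,y')^2.
$$

(2) The conjugation representation of $\bF_8$ on
$L^2(\cM)\ominus L^2(W^*(g))$ is a multiple of the regular representation. On
$\ell^2(\bF_8\setminus\{e\})$ it is a permutation representation with cyclic
stabilizers, and so it is weakly contained in the regular one. Kesten's formula
\cite{K} gives $\|\Phi(1-Q)\|\le\sqrt{15}/8<1/2$. Hence $\Phi$ is the product of
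$(1+Q)/2$ and a contraction commuting with $Q$. Therefore
$$
\|B\|\le\tfrac14\|(1+Q)\Theta(1+Q)\|\le\tfrac34+\tfrac14|\tau(y^*y')|
=1-\tfrac18d(y,y')^2,
$$
and $\|K(y,y')\|_2\le\|B\|^{2\ell}$.
\end{proof}

\section{Non-existence of existential embeddings}

The main result of the paper is the following.

\begin{thm}\label{T-2.1}
Let $\cN$ be an interpolated free group factor $L(\bF_t)$, $1<t\le\infty$, or a
free product of two {\rm II}$_1$ factors. Then no embedding of $\cN$ into a
matrix ultraproduct is existential.
\end{thm}

In particular this applies to the random embedding, which by
\cite[Theorem 1.3\,(2)]{HJK} excludes \cite[Conjecture 1.2]{HJK}. The theorem
says further that no other choice of matrices, random or deterministic, can
repair that conjecture.

Throughout this section we fix the constants
\begin{gather*}
m=k:=2^{12},\qquad\eta:=2^{-12},\qquad r:=e^{-14m},\qquad
\ell:=\lceil(14/r)^2\rceil,\\
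\delta:=7/\sqrt\ell,\qquad\eta_j:=2^{-j}\eta/\sqrt\ell\quad(j\ge0).
\end{gather*}
Here $m$ will be the number of equations and $k$ the number of deformed copies
of a solution. Since $\sqrt\ell\le15e^{14m}$, we have
\begin{equation}\label{F-2.1}
2\delta\le r,\qquad\log(6/\eta_0)\le16m.
\end{equation}
Let $g=(g_1,\dots,g_8)$ be Haar unitaries and let $c$ be an $m\times|W|$ array
of circular elements, all of them $*$-free. Then $W^*(g,c)\cong L(\bF_{n_0})$
with $n_0:=8+2m|W|$. We study the map $y\mapsto cf(y)$, whose values are columns
of height $m$. The first lemma is the pigeonhole principle for this map.

\begin{lemma}\label{L-2.2}
Let $(G,C)=(G^{(N)},C^{(N)})$ be norm-bounded $N\times N$ matrices, with $G$
consisting of unitaries, which converge in $*$-distribution to $(g,c)$ along a
sequence $N\to\infty$. Form $f$ with $G$. Then for all large $N$ in the sequence
there are $Y,Y'\in\U(N)$ such that
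$$
d(Y,Y')\ge2r,\qquad\|Cf(Y)-Cf(Y')\|_2\le\sqrt m/32.
$$
\end{lemma}

\begin{proof}
Let $Y$ be Haar distributed. By asymptotic freeness, $\bE\|Cf(Y)\|_2^2$
converges to $\|cf(y)\|_2^2$, where $y$ is a Haar unitary free from $(g,c)$.
This limit equals $m$ because $c$ is free from $(g,y)$. So for large $N$ we have
$\|Cf(Y)\|_2\le2\sqrt m$ with probability at least $1/2$. The ball of radius
$2\sqrt m$ in $M_N(\bC)^m$ is covered by $257^{2mN^2}\le e^{12mN^2}$ balls of
radius $\sqrt m/64$. Hence there is a set $\Omega\subset\U(N)$ of Haar measure
at least $\frac12e^{-12mN^2}$ whose image under $Y\mapsto Cf(Y)$ has diameter at
most $\sqrt m/32$.

It remains to see that $\Omega$ is not contained in a $d$-ball of radius $2r$.
Suppose that $\|Y-1\|_2\le\rho$ and $N\ge2$. Then the eigenvalues $\zeta_i$ of
$Y$ satisfy $\sum_{i<j}|\zeta_i-\zeta_j|^2\le N^2\rho^2$. By the
arithmetic-geometric mean inequality,
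$\prod_{i<j}|\zeta_i-\zeta_j|^2\le(2\rho)^{N(N-1)}$. Weyl's integration formula
now shows that a $\|\cdot\|_2$-ball of radius $\rho$ has Haar measure at most
$(2\rho)^{N(N-1)}$. A $d$-ball of radius $2r$ is covered by at most $7/r$ such
balls with $\rho=3r$. Its measure is thus at most $(7/r)e^{-13mN(N-1)}$, which
is less than that of $\Omega$ for large $N$.
\end{proof}

For each $N$ and $j\ge0$ fix a maximal $\eta_j$-separated set
$\cU_j\subset\U(N)$ for $\|\cdot\|_2$, so that
$|\cU_j|\le(3/\eta_j)^{2N^2}$. Fix also Borel maps
$Y\mapsto Y^{[j]}\in\cU_j$ with $\|Y-Y^{[j]}\|_2\le\eta_j$. The next lemma
allows us to round a unitary even when it depends on the coefficients. It is
stated for $\|\cdot\|_1$ because that norm has the Lipschitz constant needed in
Lemma \ref{L-1.1}.

\begin{lemma}\label{L-2.3}
Form $f$ with any fixed $G\in\U(N)^8$. Let $C$ be an $m\times|W|$ Ginibre array
and let $Y$ be a random unitary, which may depend on $C$. Then
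$$
\bE\bigl\|Cf(Y)-Cf(Y^{[0]})\bigr\|_1\le\sqrt m/32.
$$
\end{lemma}

\begin{proof}
Put $\Delta_j:=f(Y^{[j+1]})-f(Y^{[j]})$. Lemma \ref{L-1.2}\,(1) gives
$\|\Delta_j\|_2\le\Lambda_j:=3\eta2^{-j}$. By \eqref{F-2.1}, the pair
$(Y^{[j]},Y^{[j+1]})$ takes at most $e^{H_jN^2}$ values, where
$$
H_j:=4\log(3/\eta_{j+1})\le4(16m+j).
$$
For a fixed column $\Delta$ with $\|\Delta\|_2\le\Lambda_j$, the function
$C\mapsto\|C\Delta\|_1$ is $\Lambda_j$-Lipschitz. Its mean is at most
$(\bE\|C\Delta\|_2^2)^{1/2}\le\sqrt m\,\Lambda_j$. So Lemma \ref{L-1.1} yields
$$
\bE\|C\Delta_j\|_1\le\Lambda_j\bigl(\sqrt m+\sqrt{H_j}\bigr)
\le3\eta2^{-j}(9+2j)\sqrt m.
$$
The sum over $j\ge0$ is $66\eta\sqrt m\le\sqrt m/32$. Since
$f(Y)-f(Y^{[0]})=\sum_j\Delta_j$, the assertion follows.
\end{proof}

We now show that the conclusion of Lemma \ref{L-2.2} fails in a free product.

\begin{prop}\label{P-2.4}
Let $\cP$ be a tracial von Neumann algebra such that $\cN:=\cP*W^*(g,c)$ embeds
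into a matrix ultraproduct. If $y,y'\in\cN$ are unitaries with $d(y,y')>r$, then
$$
\|cf(y)-cf(y')\|_2\ge\sqrt m/16.
$$
\end{prop}

\begin{proof}
Suppose that $d(y,y')>r$ and $\|cf(y)-cf(y')\|_2<\sqrt m/16$. Both conditions
are open for $\|\cdot\|_2$. So we may assume that $y=\exp(ip(x,g,c))$ and
$y'=\exp(ip'(x,g,c))$, where $p,p'$ are self-adjoint $*$-polynomials and $x$ is
a finite tuple in $\cP$.

\medskip
\emph{Step 1: deformation.}\enspace
Let $c^0,\dots,c^k$ be free copies of $c$, and work in
$\cP*W^*(g)*W^*(c^0,\dots,c^k)$. For $\theta\in[0,\pi/2]$ and $1\le a\le k$ put
$$
c^a_\theta:=\cos\theta\,c^0+\sin\theta\,c^a,\qquad
y_a:=\exp(ip(x,g,c^a_\theta)),\qquad y_a':=\exp(ip'(x,g,c^a_\theta)).
$$
Each $(x,g,c^a_\theta)$ has the distribution of $(x,g,c)$. By symmetry,
$d(y_a,y_b)$ and $d(y'_a,y'_b)$ do not depend on the pair $a\ne b$. Both are
continuous in $\theta$ and vanish at $\theta=0$. Fix $\theta$ to be the first
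value at which one of them equals $\delta$, or $\theta=\pi/2$ if there is no
such value. In the first case we may assume, exchanging $y$ and $y'$ if
necessary, that $d(y_a,y_b)=\delta$ for $a\ne b$.

In both cases all $d(y_a,y_b)$ and $d(y'_a,y'_b)$ are at most $\delta$. Hence
$d(y_a,y'_b)\ge r-\delta\ge\delta$ for all $a,b$. Put $\rho_{aa}:=1$ and
$\rho_{ab}:=\cos^2\theta$ for $a\ne b$. Since
$e^{-\ell\delta^2/4}=e^{-49/4}<\eta$, Lemma \ref{L-1.2}\,(2) gives
$$
\|K(y_a,y'_b)\|_2<\eta\qu\text{for all }a,b,\qquad
\rho_{ab}\|K(y_a,y_b)\|_2<\eta\quad\text{for }a\ne b.
$$
Multiplying $y_a$ and $y_a'$ by fixed scalars of modulus one does not affect
$f$. We use this to arrange that $\|y_a-y_1\|_2\le\delta$ and
$\|y'_a-y'_1\|_2\le\delta$ for all $a$.

\medskip
\emph{Step 2: random matrix approximation.}\enspace
By the embeddability assumption there are norm-bounded deterministic matrices
$(X,G)$, with $G$ consisting of unitaries, which converge in $*$-distribution to
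$(x,g)$ along a sequence $N\to\infty$. Let $\bfC=(C^0\ C^1\,\cdots\,C^k)$ be an
$m\times(k+1)|W|$ Ginibre array. Define $C^a_\theta$, $Y_a$ and $Y'_a$ by the
formulas of Step 1, with the same scalar factors. Each $C^a_\theta$ is again a
Ginibre array. By asymptotic freeness, the event $\Omega_N$ on which all of the
following hold has probability tending to $1$:
\begin{gather}
\|C^a_\theta(f(Y_a)-f(Y'_a))\|_2\le\sqrt m/16,\label{F-2.2}\\
\|Y_a-Y_1\|_2\le\delta+\eta_0,\qquad
\|Y'_a-Y'_1\|_2\le\delta+\eta_0,\label{F-2.3}\\
\|K(Y_a,Y'_b)\|_2\le\eta,\qquad
(1-\delta_{ab})\rho_{ab}\|K(Y_a,Y_b)\|_2\le\eta.\label{F-2.4}
\end{gather}
Here $\delta_{ab}$ is the Kronecker symbol. Write $\widehat Y:=Y^{[0]}$. Define
$\xi:=(\widehat Y_a,\widehat Y'_a)_{a=1}^k$ on $\Omega_N$, and $\xi:=*$ on its
complement. By \eqref{F-2.3}, each $\widehat Y_a$ lies within $\delta+3\eta_0$
of $\widehat Y_1$, and likewise for $\widehat Y_a'$. So the number of values of
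$\xi$ is at most
\begin{equation}\label{F-2.5}
1+(3/\eta_0)^{4N^2}(7+14/\eta)^{4(k-1)N^2}\le e^{(64m+44k)N^2}=e^{108mN^2}.
\end{equation}
We used \eqref{F-2.1} and $\log(7+14/\eta)<11$.

\medskip
\emph{Step 3: the rank of the equations.}\enspace
Fix a value $\xi\ne*$, and put
$\Delta_a:=f(\widehat Y_a)-f(\widehat Y'_a)$. Let $D$ be the $(k+1)|W|\times k$
matrix over $M_N(\bC)$ whose $a$th column has $\cos\theta\,\Delta_a$ in block
$0$, $\sin\theta\,\Delta_a$ in block $a$, and zeros elsewhere. Then
$$
\bfC D=\bigl(C^1_\theta\Delta_1\ \cdots\ C^k_\theta\Delta_k\bigr),\qquad
(D^*D)_{ab}=\rho_{ab}\Delta_a^*\Delta_b.
$$
Expanding the last product, we get $D^*D=1+A+E$, where
\begin{align*}
A_{ab}&:=\rho_{ab}K(\widehat Y'_a,\widehat Y'_b),\\
E_{ab}&:=\rho_{ab}\bigl((1-\delta_{ab})K(\widehat Y_a,\widehat Y_b)
-K(\widehat Y_a,\widehat Y'_b)-K(\widehat Y'_a,\widehat Y_b)\bigr).
\end{align*}
The matrix $A$ is positive, since it is the Schur product of a positive scalar
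matrix and a Gram matrix. Each column $f(\cdot)$ has operator norm $1$. So by
Lemma \ref{L-1.2}\,(1), rounding both arguments of $K$ changes it by at most
$2\sqrt2\,\eta\le3\eta$ in $\|\cdot\|_2$. With \eqref{F-2.4} this gives
$\|E_{ab}\|_2\le12\eta$, and hence $\|E\|_2\le12\eta k=12$.

Let $\Pi$ be the spectral projection of $D^*D$ for $[1/2,\infty)$, and put
$k':=\|\Pi\|_2^2\le k$. The compression of $E$ to $1-\Pi$ is at most
$-\frac12(1-\Pi)$. Therefore $k-k'\le4\|E\|_2^2\le576$, so that $k'\ge k/2$.
Define the partial isometry $V:=D(D^*D)^{-1/2}\Pi$ and the function
$$
\ffi_\xi(\bfC):=\|\bfC V\|_1.
$$
It is $\sqrt k$-Lipschitz because $\|V\|_2=\sqrt{k'}$. Finally put $\ffi_*:=0$.

\medskip
\emph{Step 4: application of the TCI.}\enspace
On $\Omega_N$ we have
$\ffi_\xi(\bfC)\le\sqrt2\sum_a\|C^a_\theta\Delta_a\|_1$. Applying \eqref{F-2.2}
and Lemma \ref{L-2.3}, the latter to both $Y_a$ and $Y_a'$, we obtain
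\begin{equation}\label{F-2.6}
\bE\,\ffi_\xi(\bfC)\le\sqrt2\,k\Bigl(\frac1{16}+\frac2{32}\Bigr)\sqrt m
=\frac{k\sqrt m}{4\sqrt2}.
\end{equation}
Now let $\widetilde\bfC$ be an independent copy of $\bfC$, and fix $\xi\ne*$.
The non-zero singular values of $Z:=\widetilde\bfC V$ are distributed as those
of an $mN\times k'N$ matrix of independent complex Gaussians of variance $1/N$.
Hence $\bE\|Z\|_2^2=mk'$ and $\bE\|Z\|_4^4=mk'(m+k')$. H\"older's inequality
$\bE\|Z\|_2^2\le(\bE\|Z\|_1)^{2/3}(\bE\|Z\|_4^4)^{1/3}$ and the bounds
$k/2\le k'\le m$ give
$$
\bE\|Z\|_1\ge\frac{mk'}{\sqrt{m+k'}}\ge\frac{k\sqrt m}{2\sqrt2}.
$$
Combining this with \eqref{F-2.5}, \eqref{F-2.6} and Lemma \ref{L-1.1}, we get
$$
\bP(\Omega_N)\frac{k\sqrt m}{2\sqrt2}-\frac{k\sqrt m}{4\sqrt2}\le\sqrt{108\,km}.
$$
Letting $N\to\infty$ yields $k/32\le108$. This is a contradiction, since
$k/32=128$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-2.1}]
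Suppose that $\cN\subset\cM=\prod_{i\to\omega}M_{N_i}(\bC)$ is existential. By
$2^\circ$ and $3^\circ$ in \S\S1.2, we may pass to a small corner and assume
that $\cN=\cP*L(\bF_{n_0})=\cP*W^*(g,c)$. Represent $(g,c)$ by norm-bounded
matrices $(G_i,C_i)$, with $G_i$ consisting of unitaries.

The conclusion of Lemma \ref{L-2.2} holds for $\omega$-almost all $i$. Indeed,
otherwise we could choose a sequence of indices at which it fails, along which
$N_i\to\infty$ and $(G_i,C_i)$ converges in $*$-distribution to $(g,c)$. Hence
there are unitaries $y,y'\in\cM$ with
$$
d(y,y')\ge2r,\qquad\|cf(y)-cf(y')\|_2\le\sqrt m/32.
$$
Both left-hand sides are continuous functions of finitely many $*$-moments of
$(g,c,y,y')$. By $1^\circ$ in \S\S1.2, there are unitaries $y,y'\in\cN$ with
$d(y,y')>r$ and $\|cf(y)-cf(y')\|_2<\sqrt m/16$. This contradicts Proposition
\ref{P-2.4}.
\end{proof}

\section{Left and right multiplications by GUE matrices}

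Let $X_1,\dots,X_n$ be independent $N\times N$ GUE matrices with
$\bE\,\tr\,X_j^2=1$. Let $L_j$ and $R_j$ be left and right multiplication by
$X_j$ on $L^2(M_N(\bC),\tr)$, and recall that $QA=\tr(A)1$.

Let $\cF$ be the full Fock space, whose orthonormal basis consists of the words
in $n$ letters. Let $a_j$ and $b_j$ be the left and right creation operators,
and put $s_j:=a_j+a_j^*$ and $t_j:=b_j+b_j^*$. Then $s=(s_1,\dots,s_n)$ is a
semicircular system, $\cF=L^2(W^*(s))$, and $t_j$ is right multiplication by
$s_j$. For a non-commutative polynomial $P$ in $2n+1$ self-adjoint variables put
$$
\pi_0(P):=P(s,t,Q)\ \text{ on }\cF,\qquad
\pi_1(P):=P(s\otimes1,1\otimes t,0)\ \text{ on }\cF\otimes\cF.
$$
These correspond to the trivial and the coarse bimodule.

\begin{thm}\label{T-3.1}
For every such $P$ we have, almost surely,
$$
\limsup_{N\to\infty}\|P(L,R,Q)\|\le\max\bigl\{\|\pi_0(P)\|,\|\pi_1(P)\|\bigr\}.
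$$
\end{thm}

For a word $w$, let $p_w$ be the polynomial such that $p_w(s)$ maps the empty
word to $w$. For $h\ge0$ put
$$
Q_h:=\sum_{|w|\le h}p_w(L)\,Q\,p_w(L)^*,\qquad\text{so that}\qquad
Q_hA=\sum_{|w|\le h}\tr(p_w(X)^*A)\,p_w(X).
$$
The theorem has the following consequence.

\begin{cor}\label{C-3.2}
Let $\beta$ be a polynomial in the first $2n$ variables, and let $\eps>0$. Then
there is an $h$ such that, almost surely,
$$
\limsup_{N\to\infty}\|\beta(L,R)(1-Q_h)\|\le\|\pi_1(\beta)\|+\eps.
$$
\end{cor}

\begin{proof}
We have $\pi_1(Q_h)=0$, while $\pi_0(Q_h)$ is the projection onto the words of
length at most $h$. Hence $\|\pi_0(\beta(1-Q_h))\|$ decreases to the essential
norm of $\pi_0(\beta)$. By Theorem \ref{T-3.1}, it suffices to bound this
essential norm by $\|\pi_1(\beta)\|$.

That bound is the Akemann-Ostrand property \cite{AO} for semicircular systems
\cite{Sh}, and we recall its proof. Define an isometry
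$V:\cF\to\cF\otimes\cF$ by $Vw:=(|w|+1)^{-1/2}\sum_{w=uv}u\otimes v$. On the
span of the words of length $D$, the operators $Va_j-(a_j\otimes1)V$ and
$Va_j^*-(a_j^*\otimes1)V$ have norm $O(D^{-1/2})$. The same holds for $b_j$ and
$1\otimes b_j$. So $\pi_0(\beta)-V^*\pi_1(\beta)V$ is compact.
\end{proof}

To prove the theorem we use the Segal-Bargmann model of the GUE, whose large
$N$ limit was studied in \cite{Bi}, together with invariant theory. Consider the
holomorphic polynomial maps $T$ from $M_N(\bC)^n$ to the operators on
$L^2(M_N(\bC))$. Give them the Hilbert-Schmidt inner product, averaged over a
Ginibre tuple $Z=(Z_1,\dots,Z_n)$. Different degrees are orthogonal. Define
operators on this space by
$$
(\mathbf a_jT)(Z)A:=Z_j\,(T(Z)A),\qquad(\mathbf b_jT)(Z)A:=(T(Z)A)\,Z_j,\qquad
(\mathbf QT)(Z):=Q\,T(Z).
$$
Let $M_{j,pq}$ be multiplication by the entry $(Z_j)_{pq}$. This is a bosonic
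creation operator. The operators $M_{j,pq}+M_{j,qp}^*$ commute, and in the
vacuum state they have the joint moments of the entries $(X_j)_{pq}$. So if $I$
is the constant map whose value is the identity operator, then
\begin{equation}\label{F-3.1}
\bE\,\Tr\,P(L,R,Q)
=\bigl\langle P(\mathbf a+\mathbf a^*,\mathbf b+\mathbf b^*,\mathbf Q)I,I\bigr\rangle,
\qquad\|I\|^2=N^2.
\end{equation}

Let $\cE_D$ be the space of homogeneous $T$ of degree $D$ that are equivariant
under unitary conjugation. The operators above and their adjoints commute with
the action of $\U(N)$, so they preserve $\bigoplus_D\cE_D$. Let $u,v$ be words
and let $\mu$ be a finite multiset of non-empty cyclic words. Put
$\Tr_\mu(Z):=\prod_{w\in\mu}\Tr\,Z_w$, where $Z_w$ is the product of the $Z_j$
spelled by $w$, and define
$$
T^0_{u,v,\mu}(Z)A:=\Tr_\mu(Z)\,\tr(Z_vA)\,Z_u,\qquad
T^1_{u,v,\mu}(Z)A:=N^{-1}\Tr_\mu(Z)\,Z_uAZ_v.
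$$
Let $\cK=\bigoplus_D\cK_D$ be the Hilbert space with orthonormal basis
$e^i_{u,v,\mu}$ ($i=0,1$), graded by the total length of $u$, $v$ and $\mu$.

\begin{lemma}\label{L-3.3}
There are positive integers $z_\mu$, depending only on $\mu$, such that the
linear map $J_D$ given by
$J_De^i_{u,v,\mu}:=z_\mu^{-1/2}T^i_{u,v,\mu}$ sends $\cK_D$ onto $\cE_D$ and
satisfies
$$
\|J_D^*J_D-1\|\le e^{(D+2)^2/N}-1.
$$
\end{lemma}

\begin{proof}
For $\sigma\in S_{D+2}$ and $\mathbf j\in\{1,\dots,n\}^D$, define
$T_{\sigma,\mathbf j}$ by
$$
\Tr\bigl(B\,(T_{\sigma,\mathbf j}(Z)A)\bigr)
=\Tr_\sigma(Z_{j_1},\dots,Z_{j_D},A,B).
$$
Here $\Tr_\sigma$ is the product, over the cycles of $\sigma$, of the traces of
the corresponding products of matrices. These maps span $\cE_D$ by the first
fundamental theorem for matrix invariants \cite{Pr}.

The group $S_D$ acts on the pairs $(\sigma,\mathbf j)$ by relabeling the first
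$D$ points. The orbits correspond to the data $(i,u,v,\mu)$, with $i=0$ exactly
when $A$ and $B$ lie in different cycles. On such an orbit
$T_{\sigma,\mathbf j}=NT^i_{u,v,\mu}$. An element of the stabilizer fixes the
cycles through $A$ and $B$ pointwise, so the order $z_\mu$ of the stabilizer
depends only on $\mu$. Identify $e^i_{u,v,\mu}$ with the $\ell^2$-normalized
indicator function of its orbit. Then $\cK_D$ is the space of $S_D$-invariant
functions $\kappa(\sigma,\mathbf j)$, and
$$
J_D\kappa=\frac1{N\sqrt{D!}}\sum_{\sigma,\mathbf j}
\kappa(\sigma,\mathbf j)\,T_{\sigma,\mathbf j}.
$$

Write $\#\sigma$ for the number of cycles of $\sigma$. The Wick formula gives
$$
\langle T_{\sigma,\mathbf j},T_{\sigma',\mathbf j'}\rangle
=N^{-D}\sum_{\pi\in S_D:\ \pi\mathbf j'=\mathbf j}
N^{\#(\sigma^{-1}\pi\sigma'\pi^{-1})}.
$$
By the invariance of $\kappa$, all $\pi$ contribute equally to
$\|J_D\kappa\|^2$. Therefore
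$$
\|J_D\kappa\|^2=\sum_{\mathbf j}\sum_{\sigma,\sigma'}
\kappa(\sigma,\mathbf j)\overline{\kappa(\sigma',\mathbf j)}\,
N^{\#(\sigma^{-1}\sigma')-D-2}.
$$
The terms with $\sigma=\sigma'$ sum to $\|\kappa\|^2$. The other terms come from
a convolution operator on $S_{D+2}$, whose norm is at most
$$
\sum_{\sigma\ne e}N^{\#\sigma-D-2}
=\prod_{q=1}^{D+1}\Bigl(1+\frac qN\Bigr)-1\le e^{(D+2)^2/N}-1.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-3.1}]
Define operators on $\cK$ by
\begin{gather*}
\hat a_je^i_{u,v,\mu}:=e^i_{ju,v,\mu},\qquad
\hat b_je^0_{u,v,\mu}:=e^0_{uj,v,\mu},\qquad
\hat b_je^1_{u,v,\mu}:=e^1_{u,vj,\mu}.
\end{gather*}
Let $\hat Q$ be the projection onto the span of the vectors
$e^0_{\emptyset,v,\mu}$. Then
$P(\hat a+\hat a^*,\hat b+\hat b^*,\hat Q)$ is a direct sum of copies of
$\pi_0(P)$ and $\pi_1(P)$. Its norm is therefore
$\nu:=\max\{\|\pi_0(P)\|,\|\pi_1(P)\|\}$. Directly from the definitions,
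$$
\mathbf a_jJ_D=J_{D+1}\hat a_j,\qquad\mathbf b_jJ_D=J_{D+1}\hat b_j,\qquad
\mathbf Q\cE_D=J_D\hat Q\cK_D.
$$

Put $p:=\lceil\log^2N\rceil$ and $D_0:=2p\deg P$. By Lemma \ref{L-3.3}, the
operators $S_D:=(J_D^*J_D)^{1/2}$ tend to $1$ in norm, uniformly for
$D\le D_0+1$. We identify $\cE_D$ with $\cK_D$ by the unitary $J_DS_D^{-1}$.
Then $\mathbf a_j$ becomes $S_{D+1}\hat a_jS_D^{-1}$, and similarly for
$\mathbf b_j$. The operator $\mathbf Q$ becomes the orthogonal projection onto
$S_D\hat Q\cK_D$. So in degrees at most $D_0$, these operators and their
adjoints differ from their hatted counterparts by $o(1)$ in norm.

It follows that $(P^*P)(\mathbf a+\mathbf a^*,\mathbf b+\mathbf b^*,\mathbf Q)$
has norm at most $\nu^2+o(1)$ on equivariant maps of degree at most
$D_0-2\deg P$. Applying it $p$ times to $I$ and using \eqref{F-3.1}, we get
$$
\bE\|P(L,R,Q)\|^{2p}\le\bE\,\Tr\,(P^*P)^p(L,R,Q)\le N^2(\nu^2+o(1))^p.
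$$
Hence the probabilities $\bP(\|P(L,R,Q)\|\ge\nu+\eps)$ are summable in $N$ for
each $\eps>0$. The Borel-Cantelli lemma completes the proof.
\end{proof}

\section{The unitary case}

Let $U=(U_1,\dots,U_n)$ be independent Haar unitaries in $\U(N)$, and write
$U_g$ for the value at $U$ of $g\in\bF_n$. For
$\alpha\in\bC[\bF_n\times\bF_n]$ put
$$
\alpha(U)A:=\sum_{g,g'}\alpha(g,g')\,U_gAU_{g'}^*,\qquad A\in M_N(\bC).
$$
Let $\|\alpha\|_\lambda$ be the norm of $\alpha$ in the regular representation
of $\bF_n\times\bF_n$. The next theorem proves \cite[Conjecture 1.1]{HJK},
without the bound on the operator norm of $A$ that is assumed there.

\begin{thm}\label{T-4.1}
For every $\alpha\in\bC[\bF_n\times\bF_n]$ and $\eps>0$ there is a finite set
$F\subset\bF_n$ with the following property. Almost surely, for all large $N$,
$$
\|\alpha(U)A\|_2\le(\|\alpha\|_\lambda+\eps)\|A\|_2
$$
for every $A\in M_N(\bC)$ that satisfies $\tr(U_g^*A)=0$ for all $g\in F$.
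\end{thm}

\begin{proof}
We couple $U$ with a GUE tuple $X$ as in \cite{CM}. That is, $U_j$ and $X_j$
share a Haar distributed eigenbasis, and the increasing eigenvalues of $X_j$
are matched with the increasing arguments in $[0,2\pi)$ of the eigenvalues of
$U_j$. Let $\Sigma$ be the distribution function of the semicircle law, and put
$\psi:=\exp(2\pi i\Sigma)$. The two empirical distribution functions converge
uniformly to their continuous limits, so $\|U_j-\psi(X_j)\|\to0$ almost surely.
Also $\|X_j\|\le3$ for large $N$. The unitaries $u_j:=\psi(s_j)$ are free Haar
unitaries and generate $W^*(s)$.

Approximating $\psi$ by polynomials uniformly on $[-3,3]$, we find a polynomial
$\beta$ such that, almost surely,
$$
\limsup_{N\to\infty}\|\alpha(U)-\beta(L,R)\|\le\eps/5,\qquad
\|\pi_1(\beta)\|\le\|\alpha\|_\lambda+\eps/5.
$$
Choose $h$ for $\beta$ and $\eps/5$ by Corollary \ref{C-3.2}.

Given $\eps'>0$, choose $q_w\in\bC[\bF_n]$ with $\|p_w(s)-q_w(u)\|_2<\eps'$ for
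each $|w|\le h$. Let $F$ be the union of the supports of the $q_w$. Almost
surely, for large $N$, we have $\|p_w(X)-q_w(U)\|_2\le\eps'$ and
$\|p_w(X)\|_2\le2$. If $A$ is orthogonal to $U_g$ for all $g\in F$, then
$|\tr(p_w(X)^*A)|\le\eps'\|A\|_2$, and so
$$
\|Q_hA\|_2\le2(n+1)^h\eps'\|A\|_2.
$$
For large $N$, the norm $\|\beta(L,R)\|$ is bounded by a constant depending only
on $\beta$. So we can choose $\eps'$ small enough that
$\|\beta(L,R)Q_hA\|_2\le\eps\|A\|_2/5$. The decomposition
$$
\alpha(U)=\bigl(\alpha(U)-\beta(L,R)\bigr)+\beta(L,R)(1-Q_h)+\beta(L,R)Q_h
$$
now gives the assertion.
\end{proof}

By \cite[Theorem 1.3\,(1)]{HJK}, Theorem \ref{T-4.1} means that, almost surely,
the random embedding of $L(\bF_n)$ is weakly coarse for every free ultrafilter.
Together with Theorem \ref{T-2.1}, this shows that for matricial embeddings of
free group factors, weak coarseness is strictly weaker than being existential.

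Our results do not decide whether the values of the optimization problems in
the introduction converge as $N\to\infty$ for Haar unitaries. They show only
that these values cannot all be computed in the free group factor.

\end{document}
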